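\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\gb}{g_{\mathrm{Bolt}}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\ba}{\mathbf a}
\newcommand{\bS}{b_\Sigma}
\newcommand{\tS}{\theta_\Sigma}
\allowdisplaybreaks
\title{The two ancient Ricci flows emerging from Taub-Bolt}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Exactly two non-trivial ancient Ricci flows emerge exponentially from the Taub-Bolt metric. In one, the bolt collapses in a singularity modelled on the FIK shrinker, after which the flow continues on $\R^4$ and converges to Taub-NUT. The other exists for all time and converges to the product of a cigar and a plane.
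\end{abstract}
\maketitle

\section{Introduction}

A Ricci flat metric is a stationary solution of the Ricci flow
\[
\partial_tg=-2\Ric(g).
\]
When it is unstable, one would like to know which solutions leave it and where they go. We study these questions for Page's Taub-Bolt metric $\gb$ \cite{Page} on $M=\mathbb{CP}^2\setminus\{\mathrm{pt}\}$, normalised as in \eqref{TB}. The bolt is the zero section $\Sigma$ of $M\cong\mathcal O(-1)$. Hughes \cite{Hug1} showed that some non-trivial ancient solution emerges from $\gb$.

\begin{definition}
A complete ancient Ricci flow $g(t)$, with bounded curvature on compact time intervals, \emph{emerges exponentially} from $\gb$ if there is $\epsilon>0$ such that $\|g(t)-\gb\|_{C^j}=O(e^{\epsilon t})$ as $t\to-\infty$, for every $j$.
\end{definition}

Our main results are the following three theorems. The first makes no assumption of symmetry or of spatial decay.

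\begin{theorem}\label{thmA}
Up to time translation, exactly two non-stationary Ricci flows $g_-(t)$ and $g_+(t)$ emerge exponentially from $\gb$. Both are $U(2)$-invariant.
\end{theorem}

\begin{theorem}\label{thmB}
The flow $g_-$ connects Taub-Bolt to Taub-NUT through one singularity.
\begin{enumerate}[i)]
\item It develops a Type I singularity at a finite time $T$, and the area of $\Sigma$ is asymptotic to $4\pi(T-t)$. The parabolic rescalings at any point of $\Sigma$ converge to the Feldman--Ilmanen--Knopf (FIK) shrinker \cite{FIK}.
\item As $t\uparrow T$, the flow converges locally smoothly on $M\setminus\Sigma$ to a metric $g_T$. The completion of $g_T$ adds one point, and is the pointed Gromov--Hausdorff limit of $(M,g_-(t))$.
\item There is a smooth complete Ricci flow on $\R^4\times(T,\infty)$ which, as $t\downarrow T$, converges to this completion in the pointed Gromov--Hausdorff sense, and smoothly away from the singular point. As $t\to\infty$ it converges in the pointed Cheeger--Gromov sense to the Taub-NUT metric with the same asymptotic fibre length as $\gb$.
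\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmC}
The flow $g_+$ exists for all $t\in\R$, with uniformly bounded curvature. As $t\to\infty$ the area of $\Sigma$ is asymptotic to $\pi t^2$. For $x\in\Sigma$, the manifolds $(M,g_+(t),x)$ converge in the Cheeger--Gromov sense to the product of $\R^2$ and the cigar $ds^2+16\tanh^2(s/4)\,d\psi^2$.
\end{theorem}

Theorem \ref{thmA} rests on a computation of the Morse index. Let $L=\Delta+2\mathring R$ be the Lichnerowicz Laplacian of $\gb$ on all $L^2$ symmetric two-tensors.

\begin{theorem}\label{thmD}
The spectrum of $L$ in $(0,\infty)$ consists of one simple eigenvalue $\lambda$.
\end{theorem}

Holzegel, Schmelzer and Warnick \cite{HSW} simulated the flow out of Taub-Bolt on a bounded region, following work of Headrick and Wiseman \cite{HW} on Schwarzschild. In one direction they saw the bolt collapse and, after a surgery, convergence to Taub-NUT. The singularity was conjectured to be modelled on FIK; see \cite{Hug2}. Theorem \ref{thmB} proves this picture for the complete unstable trajectory. The closest earlier result is that of Hughes \cite{Hug2}, who glues a perturbation of FIK into Taub-Bolt and obtains a flow with surgery converging to Taub-NUT. That flow is not shown to come from Taub-Bolt, nor to become singular only on $\Sigma$. As in \cite{Hug2}, our last step is Di Giovanni's convergence theorem \cite{DG}.

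An unstable mode of $\gb$ was found numerically by Young \cite{Young}. Linear instability is proved in \cite{BO,Hug1,Oz}, and dynamical instability in \cite{KO}. These proofs bound the index only from below. Takahashi \cite{Tak} constructed an ancient flow out of Schwarzschild, and Choi and Lai \cite{CL} parametrised exponentially convergent ancient flows in the compact setting. We use scale-invariant first order quantities in the manner of \cite{IKS,App,DG}. The new ingredient in the dynamics is that two components of the traceless Ricci tensor keep their signs. This makes the area of the bolt concave in time along $g_-$ and convex along $g_+$.

We do not exclude ancient flows that approach $\gb$ more slowly than every exponential, and we do not claim that the continuation in Theorem \ref{thmB} iii) is unique.

Section \ref{secTB} collects formulae and Section \ref{secLin} proves Theorem \ref{thmD}. Section \ref{secAnc} proves Theorem \ref{thmA} and the sign conditions. Sections \ref{secMinus} and \ref{secPlus} prove Theorems \ref{thmB} and \ref{thmC}.

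\section{Taub-Bolt}\label{secTB}

\subsection{$U(2)$-invariant metrics}
Let $\sigma_i$ be left-invariant forms on $S^3$ with $d\sigma_1=2\sigma_2\wedge\sigma_3$ and cyclically. We consider metrics
\begin{equation}\label{form}
g=ds^2+b^2(\sigma_1^2+\sigma_2^2)+c^2\sigma_3^2,
\end{equation}
with orthonormal coframe $e^0=ds$, $e^1=b\sigma_1$, $e^2=b\sigma_2$, $e^3=c\sigma_3$. On $M$, the function $b$ is even in $s$, and $c$ is odd with $c_s(0)=1$. A subscript $\Sigma$ denotes the value at $s=0$, so the bolt has area $\pi\bS^2$. On $\R^4$, both $b$ and $c$ are odd with derivative $1$ at the origin. Set
\begin{gather*}
Q=\frac cb,\qquad p=b_s,\qquad q=c_s,\qquad z=\frac pb,\qquad w=\frac qc,\qquad m=\frac c{b^2},\\
N=z^2-m^2,\qquad \theta=\frac zm=\frac pQ,\qquad \Psi=\frac N{Q^2}=\frac{\theta^2-1}{b^2}.
\end{gather*}
Note that $zw=\theta q/b^2$. On radial functions $\Delta=\partial_s^2+(2z+w)\partial_s$. The sectional curvatures are
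\begin{equation}\label{K}
K_{01}=-z_s-z^2,\quad K_{03}=-w_s-w^2,\quad K_{12}=\frac4{b^2}-3m^2-z^2,\quad K_{13}=m^2-zw,
\end{equation}
and the remaining curvature components are multiples of $(q-pQ)/b^2$.

For a diagonal invariant tensor $k$ with eigenvalues $k_0,k_1=k_2,k_3$, put
\[
A_k=k_0+k_3-2k_1,\qquad B_k=k_0-k_3.
\]
Smoothness gives $B_k=O(s^2)$ at $\Sigma$. If $k$ is traceless, then $|k|^2=\frac14A_k^2+\frac12B_k^2$. With $\gamma_{01}=\gamma_{02}=z^2$, $\gamma_{03}=w^2$ and $\gamma_{13}=\gamma_{23}=m^2$, one has
\begin{equation}\label{Lich}
(\Delta k+2\mathring Rk)_i=\Delta k_i+2\sum_{j\ne i}\big(\gamma_{ij}(k_j-k_i)+K_{ij}k_j\big).
\end{equation}
We write $R_i$ for the Ricci eigenvalues, $R$ for the scalar curvature, and
\[
A=A_{\Ric}=2(K_{03}-K_{12}),\qquad B=B_{\Ric}=2(K_{01}-K_{13}).
\]
Then $z_s=zw-z^2-m^2-B/2$ and $m_s=m(w-2z)$, so
\begin{equation}\label{Psis}
m\theta_s=N-\tfrac12B,\qquad \Psi_s=-zB/Q^2.
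\end{equation}

\subsection{The Taub-Bolt metric}
Let $\varrho_1=r+1$, $\varrho_2=r+3$ and $V=r(r+\frac32)/(\varrho_1\varrho_2)$. Then
\begin{equation}\label{TB}
\gb=V^{-1}dr^2+4\varrho_1\varrho_2(\sigma_1^2+\sigma_2^2)+16V\sigma_3^2,\qquad r\ge0.
\end{equation}
For this metric $\theta=r+2$, $\Psi=\frac14$ and $4-p^2=Q^2+2\theta q$. We shall also use
\begin{align*}
\Gamma_1&=z+m=\sqrt V/\varrho_1,& X_1&=q-Q^2=\varrho_1^{-2},& P_1&=\varrho_1^{-3},\\
\Gamma_2&=z-m=\sqrt V/\varrho_2,& X_2&=q+Q^2=9\varrho_2^{-2},& P_2&=9\varrho_2^{-3}.
\end{align*}
The curvatures are $K_{03}=K_{12}=-2K_{01}=-2K_{13}=\frac14(P_1+P_2)$.

\subsection{Evolution equations}
Write $\Box=\partial_t-\Delta$, where $\partial_t$ is taken at a fixed point of the manifold. Put $Z=B+2N$ and
\[
U_1=2K_{03}+2K_{12}-4z^2-4m^2,\qquad U_2=2R_1-2K_{03}-4w^2-2z^2-2m^2.
\]

\begin{lemma}
A Ricci flow of the form \eqref{form} satisfies
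\begin{align}
&\Box\log b=-4b^{-2}+2m^2,\qquad \Box\log c=-2m^2,\qquad \Box\log Q=4(1-Q^2)b^{-2},\label{ebc}\\
&\Box p=-2zp_s+p\big((4-p^2)b^{-2}-w^2-6m^2\big)+4Qmw,\label{ep}\\
&\Box q=(2K_{03}-2z^2-6m^2)q+8Q^2mz,\qquad\text{where } K_{03}q=-wq_s,\label{eq}\\
&\partial_t\theta=-\frac{\frac12B_s+(z+w)B}{m}=\theta_{ss}+(3w-2z)\theta_s+2m(z-2w)(\theta^2-1),\label{eth}\\
&\Box A=U_1A-(4N+B)B,\qquad \Box B=U_2B-2NA,\label{eAB}\\
&\Box Z=-(A+4w^2+6z^2+2m^2)Z+8N\big((4-2Q^2)b^{-2}+zw\big).\label{eZ}
\end{align}
Where $N>0$ we also have, with $\beta=B/N$,
\begin{equation}\label{ePsi}
\Box\log\Psi=8b^{-2}-4zw-2z^2-2m^2+2\beta(N-zw)+\tfrac12\beta^2(z^2+m^2).
\end{equation}
On the bolt,
\begin{equation}\label{bolt}
\frac d{dt}\bS^2=-2\bS^2R_1=4(\tS-2),\qquad \frac d{dt}\tS=-2\bS^2\lim_{s\to0}\frac B{s^2}.
\end{equation}
\end{lemma}

\begin{proof}
Equations \eqref{ebc} restate $\partial_t\log b=-R_1$ and $\partial_t\log c=-R_3$. Since $[\partial_t,\partial_s]=R_0\partial_s$ and $(2z+w)_s=-R_0-2z^2-w^2$, a radial function satisfies $\Box f_s=(\Box f)_s-(2z^2+w^2)f_s$. Hence
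\[
\Box z=(8b^{-2}-2z^2-w^2)z+4m^2(w-2z),\qquad \Box w=-(2z^2+w^2)w-4m^2(w-2z).
\]
The product rule gives \eqref{ep} and \eqref{eq}. With the formulae for $z_s$ and $m_s$, it also gives
\begin{equation}\label{eN}
\Box N=N(16b^{-2}-4w^2+4zw-6z^2-10m^2)+2B(zw-z^2-m^2)-\tfrac12B^2.
\end{equation}

Differentiating $\theta=(b^2)_s/2c$ gives $\partial_t\theta=A\theta-(R_1)_s/m$. The contracted Bianchi identity reads $(R_1)_s=\frac12B_s+zA+(z+w)B$. This proves the first equality in \eqref{eth}, and the second follows from \eqref{Psis}.

In the frame $e_i$, the quantity $\partial_tR_i$ is given by \eqref{Lich} with $k=\Ric$. Taking the combinations $A$ and $B$ gives \eqref{eAB}. Since $U_2=B-A+2m^2-4zw-4w^2-2z^2$, adding twice \eqref{eN} to the equation for $B$ gives \eqref{eZ}. Equation \eqref{ePsi} follows from \eqref{eN}, \eqref{ebc} and $N_s/N=2(w-z)-z\beta$.

Finally, on $\Sigma$ we have $K_{12}=4/b^2$ and $K_{01}=K_{13}=-\theta/b^2$. Together with \eqref{eth} at $s=0$, this gives \eqref{bolt}.
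\end{proof}

\section{Linear instability of Taub-Bolt}\label{secLin}

In this section $g=\gb$ and
\[
\ba(k)=\int_M|\nabla k|^2-2\langle\mathring Rk,k\rangle .
\]
On multiples of $g$ the operator $L$ is the scalar Laplacian, so only traceless tensors matter. Let $\xi=ce_3$ be the generator of the Hopf action. We complexify and split according to the \emph{charge} $n\in\mathbb Z$, defined by $\mathcal L_\xi k=ink$. This splitting is orthogonal for $\ba$.

The forms $\omega_1=e^{03}-e^{12}$ and $\omega_2=e^{03}+e^{12}$ are smooth on $M$ and have opposite duality. Let $\Lambda_i\ni\omega_i$ be the corresponding halves of $\Lambda^2$. We have $d\omega_i=2\Gamma_ie^0\wedge\omega_i$, and $\varrho_i^{-2}\omega_i$ is a K\"ahler form for $\varrho_i^{-2}g$. Twice the Weyl operator has eigenvalue $P_i$ on $\omega_i$, and $-P_i/2$ on its complement in $\Lambda_i$. Composition of two-forms identifies the traceless symmetric tensors with $\Lambda_1\otimes\Lambda_2$, and $2\mathring R$ acts as the sum of these two operators.

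\subsection{Non-zero charge}

\begin{lemma}\label{charged}
If $k$ is traceless with charge $n\neq0$, then $\ba(k)\ge0$.
\end{lemma}

\begin{proof}
We may assume that $k$ is smooth with compact support. As an infinitesimal rotation, $\omega_i$ acts on $\Lambda_i$ with eigenvalues $2\sqrt{-1}\,\epsilon_i$, where $\epsilon_i\in\{-1,0,1\}$. This splits $k$ into nine components $k_\epsilon$. The splitting is preserved by $\nabla_{e_0}$, $\nabla_{e_3}$ and $\mathring R$. Since $\nabla\xi=\frac12(X_1\omega_1+X_2\omega_2)$, we have
\[
|\nabla_{e_3}k_\epsilon|=c^{-1}|n\pm\epsilon_1X_1\pm\epsilon_2X_2|\,|k_\epsilon|,\qquad 0<X_1\le X_2\le1.
\]
Discard $\nabla_{e_1}k$ and $\nabla_{e_2}k$, and put $\phi=|k_\epsilon|$. If $\epsilon_1\epsilon_2\ne0$, the curvature term has the good sign. In the other cases it suffices to show $\int\phi_s^2+F\phi^2\ge0$, with $F$ as listed below.

Expanding $\int(\phi_s+y\phi)^2\ge0$ reduces this to finding a radial function $y$ with
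\[
D:=F+\dv(ye_0)-y^2\ge0.
\]
There is no boundary term at $\Sigma$ if $y$ is bounded, or if $y=O(1/s)$ and $\phi|_\Sigma=0$. With $v=(1-X_2)/c$, we have
\[
\dv(\Gamma_ie_0)=\Gamma_i^2+\tfrac12P_i,\qquad \dv(ve_0)=\tfrac12P_2+2zv.
\]

\emph{Case $\epsilon=(0,0)$.} Here $F=c^{-2}-P_1-P_2$. The coefficient of $\omega_1\circ\omega_2$ is a smooth function of non-zero charge, so $\phi|_\Sigma=0$. Take $y=2z-w$. By \eqref{ebc} and $K_{12}+2K_{13}=0$,
\[
D=\frac{1-q^2}{c^2}+4m^2-2z^2\ge\frac{1-X_2}{c^2}-2N
=\frac{r^5+12r^4+16r^3-14r^2-9r+18}{8\varrho_1^2\varrho_2^2(2r+3)}.
\]
This is positive, because $16r^3+4r\ge16r^2$ and $12r^4+18>13r$.

\emph{Case $\epsilon=(0,\pm1)$.} Here $F=v^2-P_1+\frac12P_2$. Take $y=\frac32\Gamma_1+\frac12v$. Then
\begin{align*}
D&=-\tfrac14P_1+\tfrac34P_2-\tfrac34\Gamma_1^2+(z-\tfrac32\Gamma_1)v+\tfrac34v^2\\
&=\frac{r(6r^6+80r^5+212r^4+128r^3-74r^2+48r+144)}{64\varrho_1^3\varrho_2^3(2r+3)}.
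\end{align*}
This is non-negative, because $128r^3+48r\ge74r^2$.

\emph{Case $\epsilon=(\pm1,0)$.} Here $F=(1-X_1)^2c^{-2}+\frac12P_1-P_2$. Take $y=\Gamma_2$. Then
\[
D=\frac{r(r+2)^2\varrho_2}{8\varrho_1^3(2r+3)}+\frac{P_1-P_2}2\ge\frac{r^2+r+2}{4\varrho_1^3}-\frac9{2\varrho_2^3}.
\]
This is positive, because $(r^2+r+2)\varrho_2^3-18\varrho_1^3$ has positive coefficients.
\end{proof}

\subsection{Zero charge}
The second variation of the total scalar curvature at $g$ is $-\frac12\mathcal E$, where for compactly supported $\psi$ and traceless $k$,
\begin{equation}\label{EH}
\mathcal E(k+\psi g)=\ba(k)-2\|\dv k\|^2+4\langle\dv k,d\psi\rangle-6\|d\psi\|^2\le\ba(k).
\end{equation}
The form $\mathcal E$ is unchanged by adding $\mathcal L_Yg$ with $Y$ compactly supported.

Let $J$ be the complex structure of $\omega_2$, and put $\varphi=1/\varrho_2$ and $\tilde\omega=\varphi^2\omega_2$. Then $\varphi$ is a Hamiltonian for a constant multiple of $\xi$. The next lemma uses the weighted total scalar curvature of Apostolov and Maschler \cite{AM}.

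\begin{lemma}\label{AK}
If $\eta$ is a compactly supported, $\xi$-invariant, $J$-anti-invariant symmetric tensor, then $\mathcal E(\eta)\ge0$.
\end{lemma}

\begin{proof}
The metrics $\tilde g_t=\varphi^2g(e^{t\eta}\cdot,\cdot)$ are almost K\"ahler with symplectic form $\tilde\omega$. Their almost complex structures $J_t=e^{-t\eta}J$ are $\xi$-invariant. We use two standard facts about the Hermitian scalar curvature $s^H_t$. First, $s^H_t-R(\tilde g_t)$ is a positive multiple of $|\nabla J_t|^2$. Second, by Donaldson's formula \cite{Don}, a function $f$ with Hamiltonian field $X_f$ satisfies
\[
\frac d{dt}\int fs^H_t\,\tilde\omega^2=\kappa\int\langle J_t\dot J_t,\mathcal L_{X_f}J_t\rangle\,\tilde\omega^2
\]
for a universal constant $\kappa$. This is a pointwise identity followed by integration by parts, so it applies to compactly supported variations.

Integrate over a fixed compact set containing a neighbourhood of the support of $\eta$. Up to an additive constant, the total scalar curvature of $\varphi^{-2}\tilde g_t$ is $\mathcal S_1-\mathcal S_2$. Here
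\[
\mathcal S_1(t)=\int\big(\varphi^{-2}s^H_t+6\varphi^{-4}|d\varphi|^2_{\tilde g_t}\big)\frac{\tilde\omega^2}2,
\]
while $\mathcal S_2\ge0$ and $\mathcal S_2(0)=0$.

For $f=\varphi^{-2}$ we have $X_f=uX_\varphi$ with $u=-2\varphi^{-3}$. Since $\mathcal L_{X_\varphi}J_t=0$,
\[
\mathcal L_{X_f}J_t=du\otimes J_tX_\varphi-(du\circ J_t)\otimes X_\varphi .
\]
Hence $\mathcal S_1'(t)=\kappa'\int\varphi^{-4}\,\partial_t\tilde g_t(\nabla\varphi,\nabla\varphi)\,\tilde\omega^2$, with $\kappa'$ independent of $\eta$ and $t$. Since $g$ is Ricci flat and $\mathcal S_2'(0)=0$, we have $\mathcal S_1'(0)=0$ for every $\eta$. Taking $\eta=\chi(r)(e^0\otimes e^0-e^3\otimes e^3)$ for a bump function $\chi$ shows that $\kappa'=0$. So $\mathcal S_1$ is constant, and the total scalar curvature is maximal at $t=0$.
\end{proof}

Let $\mathbb H$ be the completion of the compactly supported, traceless, $\xi$-invariant tensors in the norm $\|\nabla k\|_2+\|k/\varrho_1\|_2$. The form $\ba$ is continuous on $\mathbb H$. Let $\mathcal K\subset\mathbb H$ be the closed span of the tensors $\eta$ of Lemma \ref{AK} and the traceless parts of $\mathcal L_Yg$, for compactly supported $\xi$-invariant $Y$. By Lemma \ref{AK} and \eqref{EH}, $\ba\ge0$ on $\mathcal K$.

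\begin{lemma}\label{codim}
The codimension of $\mathcal K$ in $\mathbb H$ is at most one.
\end{lemma}

\begin{proof}
A continuous functional vanishing on $\mathcal K$ is a traceless distributional tensor $S$ which is $\xi$-invariant, $J$-invariant and divergence-free. Thus $S=\tilde\omega\circ F$, with $F$ a section of $\Lambda_1$. Since $\tilde\omega$ is closed and of opposite duality to $F$, we have $\dv S=\pm\tilde\omega(\dv F)$. So $F$ is closed and coclosed, and hence smooth.

As $M$ is simply connected, $\iota_\xi F=du$ for a $\xi$-invariant function $u$ vanishing on $\Sigma$, and $u$ determines $F$. The coefficient of $\omega_1$ in $F$ is $-u_r/4$. The $e^{012}$ component of $dF=0$ reads
\[
(\varrho_1^2u_r)_r=-\frac{\varrho_1^2}{r(r+\frac32)}\,\Delta_{S^2}u,
\]
where $S^2$ is the unit sphere.

Let $u_H(r)$ be the coefficient in $u$ of a spherical harmonic $H$ of degree at least $1$, and suppose $u_H\not\equiv0$. We have $u_H(0)=0$, and $u_H$ has no positive maximum or negative minimum. So we may assume $u_H\ge0$. Since $\varrho_1^2\ge r(r+\frac32)$, we get $(\varrho_1^2u_H')'\ge2u_H$, that is, $(\varrho_1^3u_H'-\varrho_1^2u_H)'\ge0$. Therefore $u_H/\varrho_1$ is non-decreasing, and $u_H'\ge u_H/\varrho_1\ge\epsilon>0$ for large $r$.

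Now let $k_\ell=\chi(r/\ell)H\,\omega_1\circ\omega_2$, with $\chi$ a bump function in $(1,2)$. Then $\|k_\ell\|_{\mathbb H}=O(\ell^{1/2})$, whereas $|S(k_\ell)|\ge\epsilon'\ell$. This contradicts the continuity of $S$. So $u$ is radial, and $F$ is a multiple of $\varrho_1^{-2}\omega_1$.
\end{proof}

\subsection{The eigentensor}

\begin{proof}[Proof of Theorem \ref{thmD}]
By Lemmas \ref{charged} and \ref{codim}, the spectral projection of $L$ onto $(0,\infty)$ has rank at most one. By \eqref{Lich}, $L$ preserves the diagonal invariant traceless tensors, and for these
\begin{equation}\label{aAB}
\ba(k)=\int\tfrac14\big((A_k)_s^2-U_1A_k^2\big)+\tfrac12\big((B_k)_s^2-U_2B_k^2\big)+2NA_kB_k .
\end{equation}
Take $A_k=b^{-4}$ and $B_k=0$. This is a product of two harmonic forms, a test tensor of the kind used in \cite{Oz}. By \eqref{ebc}, $(\Delta+U_1)b^{-4}=8Nb^{-4}$. So $\ba(k)=-2\int Nb^{-8}<0$, and the rank is one.
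\end{proof}

\begin{lemma}\label{hprops}
The eigentensor $h$ for $\lambda$ is diagonal, $U(2)$-invariant, traceless and divergence-free. It decays exponentially in $r$, with all its derivatives. Its sign can be chosen so that $A_h<0\le B_h$.
\end{lemma}

\begin{proof}
The diagonal invariant traceless tensors already carry positive spectrum, so $h$ is one of them. Since $g$ is Ricci flat, $\Delta\dv h=\lambda\dv h$, and so $\dv h=0$. For large $r$ we have $\Delta|h|\ge\frac\lambda2|h|$, so the decay follows from the maximum principle and elliptic estimates.

As $N\ge0$, replacing $(A_h,B_h)$ by $(-|A_h|,|B_h|)$ does not increase \eqref{aAB}. By simplicity of $\lambda$, we may assume $A_h\le0\le B_h$. The strong maximum principle applied to $(\Delta+U_1-\lambda)A_h=4NB_h$ gives $A_h<0$.
\end{proof}

\section{Constructing the ancient solutions}\label{secAnc}

\subsection{The groundwork}
For $\mu>0$ and $\delta,\tau\in\R$, define spaces $\mathcal X$ and $\mathcal Y$ of tensors on $M\times(-\infty,\tau]$ by
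\[
\|f\|_{\mathcal Y}^2=\int_{-\infty}^\tau e^{-2\mu t}\|e^{\delta r}f\|^2_{H^4}\,dt,\qquad
\|v\|_{\mathcal X}^2=\|\partial_tv\|_{\mathcal Y}^2+\int_{-\infty}^\tau e^{-2\mu t}\|e^{\delta r}v\|^2_{H^6}\,dt .
\]
Then $\|e^{\delta r}v(t)\|_{H^5}\le Ce^{\mu t}\|v\|_{\mathcal X}$.

\begin{lemma}\label{linear}
Let $\mu\neq\lambda$, and let $|\delta|$ be small depending on $\mu$. If $\mu>\lambda$, then $\partial_t-L:\mathcal X\to\mathcal Y$ is invertible. If $\mu<\lambda$, then
\[
\|v\|_{\mathcal X}\le C\|(\partial_t-L)v\|_{\mathcal Y}+Ce^{-\mu\tau}|\langle v(\tau),h\rangle_{L^2}| .
\]
The bounds are independent of $\tau$.
\end{lemma}

\begin{proof}
Suppose first that $\delta=0$. The metric has bounded geometry, so the $H^{2j}$ norm is equivalent to $\|(C-L)^j\cdot\|_2$. The spectral theorem reduces the problem to $\dot\phi+(\mu-\sigma)\phi=f$ in $L^2(-\infty,\tau)$, where $\sigma\le0$ or $\sigma=\lambda$. If $\sigma<\mu$, the unique solution is the Duhamel integral from $-\infty$, and $(\mu-\sigma)\|\phi\|\le\|f\|$. If $\sigma=\lambda>\mu$, integrate backwards from $\tau$.

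Conjugating by $e^{\delta r}$ changes the operator by $O(\delta)$ in norm. The same holds for the pairing with $h$, because $h$ decays exponentially.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

\emph{Existence.} With background $\gb$, the Ricci-de Turck flow of $\gb+v$ is $\partial_tv=Lv+\mathcal N(v)$. Here $\mathcal N(v)$ is a sum of terms $v*\nabla^2v$, $\nabla v*\nabla v$ and $\Rm*v*v$, with coefficients smooth in $v$.

Take $\mu=3\lambda/2$ and $\delta>0$ small, and put $v=\pm e^{\lambda t}h+u$. Since $H^4$ is an algebra, the map $u\mapsto\mathcal N(v)$ from the unit ball of $\mathcal X$ to $\mathcal Y$ has size $O(e^{\lambda\tau/2})$ and Lipschitz constant $O(e^{\lambda\tau})$. For $\tau\ll0$, Lemma \ref{linear} and the contraction principle give a unique solution $u$ in that ball. By parabolic regularity, $u$ and its derivatives are $O(e^{\mu t-\delta r})$. By uniqueness, $u$ is invariant under $U(2)$ and complex conjugation, so it is diagonal.

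As $h$ is traceless and divergence-free, the de Turck vector field is also $O(e^{\mu t-\delta r})$. We may therefore integrate it starting from the identity at $t=-\infty$. This gives Ricci flows of the form \eqref{form} satisfying, with all derivatives,
\begin{equation}\label{expand}
g_\pm=\gb\pm e^{\lambda t}h+O(e^{3\lambda t/2-\delta r}),\qquad \Ric(g_\pm)=\mp\tfrac\lambda2e^{\lambda t}h+O(e^{3\lambda t/2-\delta r}).
\end{equation}
We extend them to maximal complete solutions with bounded curvature on compact time intervals. These are unique, and so keep their symmetries \cite{Shi,CZ}.

\emph{Uniqueness.} Let $g(t)$ emerge exponentially with rate $\epsilon$. Take $0<\mu<\min(\epsilon,\lambda)$ and $\delta<0$ small. The volume growth is polynomial, so bounded tensors have finite weighted norm.

The number $\alpha=\langle\Ric(g(\tau)),h\rangle_{L^2}$ tends to $0$ as $\tau\to-\infty$. By \eqref{expand} and the intermediate value theorem, there is a flow $\hat g$, equal to $\gb$ or to a time translate of $g_\pm$, such that
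\[
\langle\Ric(\hat g(\tau)),h\rangle_{L^2}=\alpha,\qquad \|\hat g(t)-\gb\|_{C^j}\le C_j|\alpha|e^{\lambda(t-\tau)}\quad\text{for }t\le\tau.
\]
Put $S=\Ric(g)-\Ric(\hat g)\in\mathcal X$ and $d=g-\hat g=-2\int_{-\infty}^tS$. Then $\|d\|_{\mathcal X}\le C\|S\|_{\mathcal X}$.

Along a Ricci flow $\partial_t\Ric=\Delta^L_g\Ric$, where $\Delta^L_g$ is the Lichnerowicz Laplacian of $g$. Hence
\[
(\partial_t-L)S=(\Delta^L_g-L)S+(\Delta^L_g-\Delta^L_{\hat g})\Ric(\hat g).
\]
The right side is linear in $S$, $d$ and their first two derivatives, with coefficients tending to zero in $C^4$ as $\tau\to-\infty$. Lemma \ref{linear} gives $\|S\|_{\mathcal X}\le o(1)\|S\|_{\mathcal X}$. So for some $\tau$ we have $g=\hat g$ on $(-\infty,\tau]$, and then at all later times by \cite{CZ}. Finally, $g_+$ and $g_-$ are distinct, since by \eqref{expand} the area of $\Sigma$ moves in opposite directions. \qed

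\subsection{Preserved inequalities}
While the curvature is bounded, $\Box|\Ric|\le C|\Ric|$. The maximum principle, Shi's estimates and interpolation then show that, for $t\le t_1$ with $t_1$ less than the maximal time,
\begin{equation}\label{decay}
|\nabla^j(g_\pm(t)-\gb)|\le C_je^{-\delta r/2}.
\end{equation}
The same argument applies on $\{r\ge1\}$ whenever the curvature is bounded on $\{r\ge\frac12\}$.

\begin{lemma}\label{basic}
Along $g_\pm$ we have
\[
R\ge0,\quad Q\le1,\quad c<4,\quad \theta>1,\quad 0<q\le2,\quad 0\le p\le2,\quad Z\ge0.
\]
\end{lemma}

\begin{proof}
Complete ancient solutions have $R\ge0$ \cite{Chen}. On $\gb$ we have $Q^2<\frac12$, $\theta\ge2$ and $q\le1$. Moreover $q$, $4-c$, $2-p$ and $Z/c^2$ are bounded below by negative powers of $\varrho_1$. By \eqref{expand}, all the inequalities therefore hold for $t\ll0$. By \eqref{decay}, they hold outside a compact set up to any given time. We now apply the maximum principle to each in turn.

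The bounds on $Q$ and $c$ follow from \eqref{ebc}. The bound $\theta>1$ follows from \eqref{eth}, since $mw=q/b^2$ is bounded and $3w\theta_s\to3\theta_{ss}$ at $\Sigma$. Thus $p\ge0$ and $N\ge0$, and \eqref{eq} gives $q>0$.

The functions $q$, $p$ and $Z$ equal $1$, $0$ and $0$ on $\Sigma$. At a maximum with $q\ge2$, the right side of \eqref{eq} is at most $-4z^2-12m^2+8mz<0$. At a maximum with $p=2$, the right side of \eqref{ep} is at most $-2w^2-12m^2+4mw<0$. In \eqref{eZ}, the coefficient of $Z$ is bounded above and the last term is non-negative.
\end{proof}

\begin{proposition}\label{signs}
Along $g_\pm$ we have $\pm A\ge0$ and $\pm B\le0$. Moreover $\pm(\tS-2)$ is positive and non-decreasing in time.
\end{proposition}

\begin{proof}
Put $\alpha_1=\pm A$ and $\alpha_2=\mp B$. By \eqref{eAB},
\[
\Box\alpha_1=U_1\alpha_1+(4N+B)\alpha_2,\qquad \Box\alpha_2=U_2\alpha_2+2N\alpha_1 .
\]
By Lemma \ref{basic}, both $2N$ and $4N+B=2N+Z$ are non-negative. Let $\nu_i=\max(-\alpha_i,0)$ and $E=\int(\frac14\nu_1^2+\frac12\nu_2^2)\,dV_{g(t)}$. Multiplying by $-\nu_i$, integrating, and using $R\ge0$, we obtain
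\[
\tfrac12\dot E\le\int\tfrac14\big(U_1\nu_1^2-(\nu_1)_s^2\big)+\tfrac12\big(U_2\nu_2^2-(\nu_2)_s^2\big)+\big(2N+\tfrac14B\big)\nu_1\nu_2 .
\]
Since $U_1$ and $U_2$ are bounded above, $\dot E\le CE$ on compact time intervals.

As $t\to-\infty$, the metric and the functions $U_1$, $U_2+4w^2$, $N$ and $B$ converge uniformly to those of $\gb$. The ratio of $w$ to its value on $\gb$ tends uniformly to $1$. Comparing with \eqref{aAB} for $(A_k,B_k)=(\nu_1,-\nu_2)$ gives $\dot E\le(2\lambda+o(1))E$. On the other hand, \eqref{expand} and Lemma \ref{hprops} give $E=O(e^{3\lambda t})$. So for $t'<t\ll0$,
\[
E(t)\le e^{5\lambda(t-t')/2}E(t')\to0\qquad\text{as }t'\to-\infty .
\]
Hence $E\equiv0$.

By \eqref{bolt}, $\pm\tS$ is non-decreasing. Also $4-2\tS=\bS^2R_1$, and $h_1=-A_h/4>0$ on $\Sigma$. So \eqref{expand} gives $\pm(\tS-2)>0$ for $t\ll0$.
\end{proof}

\section{From Taub-Bolt to Taub-NUT}\label{secMinus}

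In this section $g=g_-$. Thus $A\le0\le B$ and $R_1=(R-A)/4\ge0$, and $\tS$ decreases to a limit $\theta_*\in[1,2)$.

\subsection{The singularity}

\begin{proof}[Proof of Theorem \ref{thmB} i)]
By \eqref{bolt}, $\bS^2$ is concave and strictly decreasing, so the maximal time $T$ is finite. We claim that
\begin{equation}\label{curv}
|\Rm|\le C\bS^{-2}.
\end{equation}
By \eqref{Psis}, $\Psi\le\Psi_\Sigma\le3\bS^{-2}$, so $\theta\le2b/\bS$. With Lemma \ref{basic}, this bounds every curvature component except $K_{01}$ and $K_{03}$ by $C\bS^{-2}$. The conditions $A\le0$ and $R\ge0$ give
\[
-K_{12}-2K_{01}-2K_{13}\le K_{03}\le K_{12}.
\]

It remains to bound $K_{01}$. Let $\Lambda$ be the supremum of $|\Rm|$ over $M\times(-\infty,t]$. Shi's estimates give $|\partial_sK_{01}|\le C\Lambda^{3/2}$ there. Average $K_{01}=-z_s-z^2$ over an interval of length $\epsilon\Lambda^{-1/2}$, using $|z|\le2/\bS(t)$. This yields
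\[
\Lambda\le C\epsilon\Lambda+C\epsilon^{-1}\Lambda^{1/2}\bS(t)^{-1}+C\bS(t)^{-2},
\]
and \eqref{curv} follows on taking $\epsilon$ small.

Therefore $\bS\to0$ as $t\uparrow T$, and $\bS^2\sim4(2-\theta_*)(T-t)$. Since $K_{12}=4\bS^{-2}$ on $\Sigma$, the singularity is of Type I and every point of $\Sigma$ is a Type I singular point. By Enders, M\"uller and Topping \cite[Theorem 1.1]{EMT}, every sequence of parabolic rescalings at such a point subconverges to a non-flat gradient shrinker. The functions $b$ and $c$ are increasing in $s$ and converge smoothly. So the limit is a complete flow of the form \eqref{form} on $M$, with $A\le0\le B$ and $\tS\equiv\theta_*$.

Consider $\tilde B=B/c^2\ge0$ on the limit. It vanishes on $\Sigma$ by \eqref{bolt}. By \eqref{eAB} and \eqref{ebc},
\[
\partial_t\tilde B=\tilde B_{ss}+(5w+2z)\tilde B_s+(U_2+4w^2+4m^2)\tilde B-2NA/c^2 .
\]
The coefficient of $\tilde B$ is locally bounded and the last term is non-negative. The operator $\partial_s^2+5w\partial_s$ is the radial Laplacian of the smooth metric $ds^2+c^2g_{S^5}$ on $\R^6$. So the strong maximum principle gives $B\equiv0$. Then $NA\equiv0$, and $\Psi$ is constant in space by \eqref{Psis}.

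If $\theta_*>1$, then $N>0$ off $\Sigma$, so $A\equiv0$. The limit is then Einstein with $R_1>0$, which contradicts Myers' theorem. Hence $\theta_*=1$ and $z\equiv m$, so the limit is K\"ahler with form $\omega_2$. Since $q\le2$, we have $\int^\infty ds/c=\infty$, so the complex manifold is all of $\mathcal O(-1)$. The only complete gradient K\"ahler shrinker with bounded Ricci curvature on $\mathcal O(-1)\to\mathbb{CP}^1$ is FIK \cite{FIK}, \cite[Theorem E]{CDS}.
\end{proof}

\subsection{The singular metric}
We use pseudolocality \cite[\S10]{Per}, \cite{CTY,Lu} for complete flows with bounded curvature on compact time intervals, in the following form. There is $\varepsilon>0$ with this property. Suppose that at time $t_0$ the ball $B(x,\rho)$ is $(1+\varepsilon)$-bi-Lipschitz to a Euclidean domain and has $R\ge-\rho^{-2}$. Then
\[
|\Rm|(x,t)\le(t-t_0)^{-1}+(\varepsilon\rho)^{-2}\qquad\text{for }0<t-t_0\le(\varepsilon\rho)^2,
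\]
as long as the flow exists. If also $|\Rm|\le\rho^{-2}$ on the ball at time $t_0$, the first term can be dropped.

\begin{proof}[Proof of Theorem \ref{thmB} ii)]
At a fixed point of $M\setminus\Sigma$,
\[
\partial_t\log Q=\tfrac12(B-A)\ge0,\qquad |\partial_t\log(s_r/b)|=\tfrac12|A+B|\le\partial_t\log Q .
\]
Since $Q\le1$, both $Q$ and $s_r/b$ stay between positive constants on compact subsets of $M\setminus\Sigma$, for all $t<T$. In particular $\partial_r\log b=p\,s_r/b$ is locally bounded, uniformly in time.

Choose $t_1$ close to $T$. By \eqref{decay} and pseudolocality, the curvature is bounded on $\{r\ge r_1\}\times[t_1,T)$ for some $r_1$. So $b(r_1,t)$ is bounded below. It follows that $b$ and $c$ are bounded below on $\{r\ge r_0\}$ for every $r_0>0$, and that $s_r$ is locally bounded below.

As $0\le p,q\le2$, balls of a fixed small radius centred in $\{r\ge2r_0\}$ are almost Euclidean at every time. Since $R\ge0$, pseudolocality bounds the curvature there up to time $T$. Hence $g(t)$ converges smoothly on $M\setminus\Sigma$ to a metric $g_T$. This metric satisfies \eqref{decay} on $\{r\ge1\}$.

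For $t$ close to $T$, consider the region $\{b\ge2\bS(t),\ r\le1\}$. There $\Box\log Q\ge0$. The function $Q$ is bounded below on the outer boundary, and also on the inner boundary by the convergence to FIK. So there is $Q_*>0$ with
\begin{equation}\label{cone}
Q_*\le Q\le p\le2
\end{equation}
in this region. In particular \eqref{cone} holds for $g_T$ on $\{0<r\le1\}$.

Consequently $\{r\le r_0\}$ has diameter at most $Cb(r_0,t)$, for $r_0\le1$ and $t$ close to $T$. Since $R_1\ge0$, the function $b$ is non-increasing in time. As $\bS\to0$, we conclude that $b(r_0,t)\to0$ as $(r_0,t)\to(0,T)$. This proves the remaining assertions.
\end{proof}

\subsection{Flowing through the singularity}
We obtain the continuation as a limit of surgeries at smaller and smaller scales, an approach used for neckpinches in \cite{ACK}. We need the following case of \cite[Theorem 1]{DG}.

\begin{theorem}[Di Giovanni]\label{DG}
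Let $g$ be a complete metric of the form \eqref{form} on $\R^4$, with $Q\le1$, $p,q\ge0$, $|\Rm|=O(s^{-3})$, and $c\to4$ at infinity. Then its Ricci flow is immortal. Based at the origin, it converges in the Cheeger--Gromov sense to the Taub-NUT metric with $c\to4$.
\end{theorem}

\begin{lemma}\label{liouville}
Let $g(t)$ be a complete ancient flow of the form \eqref{form} on $\R^4$, with $Q'\le Q\le1$ and $Q\le p\le2$ for a constant $Q'>0$. Then $g(t)$ is flat.
\end{lemma}

\begin{proof}
The function $u=-\log Q$ is bounded and vanishes at the origin. By \eqref{ebc}, $\Box u\le-\kappa u/b^2$ for some $\kappa>0$. On the region $\{b^2\le t-t_0\}$, whose time slices are compact, put $\bar u=(b^2/(t-t_0))^\epsilon$. By \eqref{ebc},
\[
\Box\bar u\ge-(9\epsilon+16\epsilon^2)\bar u/b^2\ge-\kappa\bar u/b^2
\]
for small $\epsilon$. Since $\bar u=1$ on the lateral boundary, the maximum principle gives $u\le(\sup u)\,\bar u$. Letting $t_0\to-\infty$ shows that $Q\equiv1$.

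The metric is therefore rotationally symmetric, with $p\ge1$. Since $R\ge0$ by \cite{Chen}, we have $(b^2(1-p^2))_s=\frac13b^3pR\ge0$. Hence $p\le1$, and so $p\equiv1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB} iii)]
\emph{Step 1: approximation.} By \eqref{cone}, $b$ is a coordinate for $g_T$ near the singular point. There
\[
g_T=p^{-2}db^2+b^2(\sigma_1^2+\sigma_2^2)+c(b)^2\sigma_3^2,\qquad 0\le c'(b)\le2/Q_*.
\]
Also $Q<1$, by the strong maximum principle. For small $\eta>0$, replace $c$ by the function $\min\{b,\max\{c(b),c(\eta)\}\}$ with its two corners smoothed. Replace $p$ by $\chi p+1-\chi$, where the cut-off $\chi$ is $0$ for $b\le2\eta$ and $1$ for $b\ge3\eta$.

This gives smooth metrics on $\R^4$ which equal $g_T$ for $b\ge3\eta$. They have $Q\ge Q_*/2$ on $\{r\le1\}$, a set we take to include the cap. They also satisfy
\begin{equation}\label{cap}
Q\le1,\qquad Q\le p\le2,\qquad 0\le q\le C_*,
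\end{equation}
with $C_*\ge2$ independent of $\eta$.

By Theorem \ref{DG}, their flows $g_\eta(t)$ exist for all $t\ge T$. The proof of Lemma \ref{basic} shows that \eqref{cap} is preserved. Here $Q=p=q=\theta=1$ at the origin, and the coefficient $m(z-2w)$ in \eqref{eth} is negative near it.

By pseudolocality, for each $r_0>0$ and all small $\eta$,
\begin{equation}\label{outer}
|\Rm|\le C(r_0)\quad\text{on }\{r\ge r_0\}\times[T,T+\tau(r_0)].
\end{equation}
Let $I=[T,T+\tau(\frac12)]$. Then $Q$ is bounded below on $\{r=1\}\times I$. Since $\Box\log Q\ge0$, we get $p\ge Q\ge Q'>0$ on $\{r\le1\}\times I$, uniformly in $\eta$. In particular $b$ and $c$ are comparable to $s$ there.

\emph{Step 2: $(t-T)|\Rm|\le C$ on $\R^4\times I$, uniformly in $\eta$.} Suppose not. Choose points $(x_i,t_i)$ maximising this quantity for a sequence $g_{\eta_i}$, and rescale so that $|\Rm|(x_i,t_i)=1$. By \eqref{outer}, $x_i\in\{r\le\frac12\}$ for large $i$. The rescaled flows have $|\Rm|\le2$ on backward time intervals whose lengths tend to infinity.

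If the rescaled $b(x_i)$ is unbounded, then along a subsequence $z$, $w$, $m$ and $1/b$ tend to zero on unit intervals about $x_i$. By \eqref{K} and Shi's bound on $\nabla\Rm$, we get $|\Rm|(x_i,t_i)\to0$, which is false. So $x_i$ stays at bounded distance from the origin. A subsequence then converges to a non-flat flow satisfying the hypotheses of Lemma \ref{liouville}, a contradiction.

\emph{Step 3: the limit.} Parametrise each $g_\eta$ by arclength at the final time of $I$. By Step 2, a subsequence converges smoothly to a complete flow on $\R^4\times(I\setminus\{T\})$ satisfying \eqref{cap}. By \eqref{outer} and Step 2, the curvature is uniformly bounded on $\{r\ge r_0\}\times I$ for each $r_0$. So the flows also converge smoothly on $(M\setminus\Sigma)\times I$, with initial metric $g_T$.

This identifies $M\setminus\Sigma$ with an open subset of $\R^4$, on which the limit tends to $g_T$ as $t\downarrow T$. The complement of $\{r>r_0\}$ has diameter at most $Cb(r_0,t)$, which gives the Gromov--Hausdorff convergence. At the final time of $I$, the limit satisfies \eqref{decay} on $\{r\ge1\}$. Theorem \ref{DG} now extends it for all time and gives convergence to Taub-NUT.
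\end{proof}

\section{The eternal solution}\label{secPlus}

In this section $g=g_+$. Thus $A\ge0$ and $-2N\le B\le0$, and $\bS^2$ is convex and strictly increasing. By \eqref{Psis} and \eqref{decay}, $\Psi$ is non-decreasing in $s$ and $\Psi\le\frac14$. Hence $\theta\le b$, and Lemma \ref{basic} gives
\begin{equation}\label{plus}
|K_{12}|+|B|+|q-pQ|b^{-2}\le Cb^{-2},\qquad |K_{13}|+|K_{01}|\le Cb^{-1}.
\end{equation}
So only $A$ remains to be bounded. By \eqref{decay}, each comparison below takes place on a compact set. For a fixed time $t_1$, write $I(t)=\int_{t_1}^t\bS^{-2}$.

\begin{lemma}\label{Abound}
For $t\ge t_1$ we have $A\le Ce^{CI(t)}$. In particular $g_+$ exists for all time.
\end{lemma}

\begin{proof}
By \eqref{eq}, \eqref{ebc} and \eqref{eAB},
\[
\Box q\ge(A-Cb^{-2})q,\qquad \Box b^{-2}\le8b^{-4},\qquad \Box A\le(A+Cb^{-2})A+Cb^{-4}.
\]
Since $b^2q$ has a positive limit at infinity, the first two inequalities give $q\ge\epsilon e^{-CI}b^{-2}$. The first and third then give
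\[
\Box\frac Aq\le2\Big\langle\nabla\log q,\nabla\frac Aq\Big\rangle+C\bS^{-2}\Big(\frac Aq+e^{CI}\Big).
\]
The maximum principle gives $A\le Ce^{CI}q$, after enlarging $C$.
\end{proof}

\begin{lemma}\label{speed}
As $t\to\infty$, we have $\bS(t)/t\to1$.
\end{lemma}

\begin{proof}
By convexity, $\bS\to\infty$. Since $-2\le\beta\le0$, equation \eqref{ePsi} gives
\[
\Box\log\Psi\ge(8-6p^2-4\theta q)b^{-2}.
\]
Also $\Box c^2=-4q^2-4Q^4$. Completing the square in $q$, we find for any $\delta>0$ that
\begin{equation}\label{key}
\Box(\log\Psi-\delta c^2)\ge b^{-2}\big(8-6p^2-\delta^{-1}(\Psi+b^{-2})\big).
\end{equation}

First take $\delta=1$. Since $p^2=c^2(\Psi+b^{-2})$ and $c<4$, the right side is positive wherever $\Psi\le\frac1{25}$ and $b\ge5$. So once $\bS\ge5$, the minimum of $\log\Psi-c^2$ cannot decrease while it is below $\log\frac1{25}-16$. Thus $\Psi$ has a positive lower bound. By \eqref{bolt},
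\begin{equation}\label{bdot}
\frac{d\bS}{dt}=2\sqrt{\Psi_\Sigma+\bS^{-2}}-4\bS^{-1}.
\end{equation}
So $\bS\ge\epsilon t$ for large $t$, and $I(\infty)<\infty$.

Now let $\delta$ be small. The right side of \eqref{key} is at least $-C_\delta\bS^{-2}$. Choose $t_1$ so large that $C_\delta I(\infty)<\delta$. Since $\Box b\le0$ and $p\le2$, the function $f=e^{4\gamma^2t-\gamma b}$ satisfies $\Box f\ge0$. If $0<4\gamma<\epsilon$, then $f\to0$ uniformly as $t\to\infty$. For $K$ large, the inequality
\[
\log\Psi-\delta c^2+Kf+C_\delta I\ge\log\tfrac14-17\delta
\]
holds at $t=t_1$ and near spatial infinity, and hence for all $t\ge t_1$. Therefore $\liminf_{t\to\infty}\log\Psi_\Sigma\ge\log\frac14-18\delta$. So $\Psi_\Sigma\to\frac14$, and \eqref{bdot} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By \eqref{plus} and Lemmas \ref{Abound} and \ref{speed}, the curvature is uniformly bounded and the area of $\Sigma$ is asymptotic to $\pi t^2$.

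Let $t_i\to\infty$. The functions $z$, $m$ and $1/b$ tend uniformly to zero, while $c$ is increasing in $s$ with $c_s(0)=1$. So a subsequence of the flows $g(t_i+t)$, based on $\Sigma$, converges to the product of a flat plane and a complete eternal flow $ds^2+c^2d\psi^2$ on $\R^2$. This second factor has $c\le4$ and bounded curvature $\lim A/2\ge0$. It is not flat, so its curvature is positive. By Daskalopoulos and \v Se\v sum \cite{DS}, a complete eternal flow on $\R^2$ with bounded positive curvature and bounded width is a cigar.

It remains to show that $\sup c=4$ on this cigar. Let $\mathcal D=\Box+2w\partial_s$. By \eqref{eq} and \eqref{ebc},
\[
\mathcal Dq\ge-14b^{-2}q,\qquad \mathcal Dc^2=-4Q^4\ge-1024\,\bS^{-4}.
\]
Fix $\zeta_1<16$, and set
\[
\zeta(t)=\zeta_1-1024\int_{t_1}^t\bS^{-4},\qquad \underline q=\eta\,e^{-15I}(\zeta-c^2).
\]
Choose $\eta\in(0,\frac1{16})$ so small that $q>\underline q$ at time $t_1$. We have $\mathcal D\underline q\le-15\bS^{-2}\underline q$. Also $q>\underline q$ on $\Sigma$ and outside a compact set. At a first point of contact we would have $\mathcal D(q-\underline q)>0$, which is impossible.

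So on the cigar $q\ge\eta e^{-15I(\infty)}(\zeta(\infty)-c^2)$. As $q\to0$ at its end, $\sup c^2\ge\zeta(\infty)$. Taking $t_1$ large and $\zeta_1$ close to $16$ gives $\sup c=4$, that is, $c=4\tanh(s/4)$. The limit is thus independent of the sequence $t_i$.
\end{proof}

\end{document}
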